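\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lh}{\hat{\ell}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{volthm}{Volume Growth Theorem}

\begin{document}

\title{Margulis asymptotics for arbitrary metrics\\ on hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

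\begin{abstract}
We prove Margulis's asymptotic formula for the volume of large balls for every smooth metric with non-arithmetic length spectrum on a closed hyperbolic 3-manifold. There is no assumption on curvature or conjugate points. The proof works in all dimensions as soon as the minimizing geodesics between one pair of points at infinity sweep out an at most three-dimensional set. We also show that the formula fails for some smooth metric on every closed manifold of dimension at least three with non-elementary hyperbolic fundamental group.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold with universal cover $X$ and volume entropy $h$. A classical theorem of Margulis \cite{Mar} says that if $M$ is negatively curved, then
\begin{equation}\label{eq:margulis}
\Vol B(x,R)\sim c(x)e^{hR}\qquad\text{as }R\to\infty,
\end{equation}
where $c$ is a positive continuous function. The formula comes from mixing of the geodesic flow for its measure of maximal entropy.

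This method has been carried well beyond negative curvature. Roblin \cite{Rob} proved orbit counting and equidistribution theorems for CAT($-1$) spaces with non-arithmetic length spectrum, and Link \cite{Lin} did so for rank one actions on Hadamard spaces. Wu \cite{Wu} proved \eqref{eq:margulis} for a class of manifolds without conjugate points that includes all such surfaces of higher genus; see \cite{CKW} for the count of closed geodesics there. Cantrell \cite{Can} treated strongly hyperbolic metrics on hyperbolic groups. In each of these settings, a point at infinity determines a Busemann function up to a constant.

It is natural to ask whether the geometry of the metric matters at all once $\pi_1(M)$ is Gromov hyperbolic. Coornaert \cite{Coo} proved that for \emph{every} metric on such a manifold, $e^{-hR}\Vol B(x,R)$ is bounded away from $0$ and $\infty$ for large $R$. As far as we know, the literature leaves open whether it converges. The difficulty is that many minimizing geodesics may join the same two points at infinity, and many Busemann functions may lie over each of them. The resulting ambiguity in distances is bounded, but a bounded error is enough to destroy \eqref{eq:margulis}.

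\subsection{Statement of results}

Throughout, $(M,g)$ is a closed, connected, smooth Riemannian manifold whose fundamental group $\Gamma$ is non-elementary and Gromov hyperbolic. We write $d$ for the distance on $X$ and $\Xb=X\cup\partial X$ for the Gromov compactification. A \emph{line} is an isometric image of $\R$ in $X$.

\begin{definition}
The \emph{stable length} of $\gamma\in\Gamma$ is $\ell(\gamma)=\lim_n d(x,\gamma^nx)/n$. The length spectrum is \emph{arithmetic} if $\ell(\Gamma)\subset c\Z$ for some $c>0$.
\end{definition}

\begin{definition}\label{def:thin}
The metric $g$ is \emph{thin} if there is at least one pair of distinct points $\xi^-,\xi^+\in\partial X$ such that the union of the lines joining them is covered by countably many smooth submanifolds of dimension at most $3$.
\end{definition}

If $\dim M\leq3$, every metric is thin. In any dimension, $g$ is thin if some pair of points at infinity is joined by only countably many lines. For $x,y\in X$, consider the measures
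\[
\mu^{x,y}_R=e^{-hR}\sum_{\gamma\in\Gamma,\ d(x,\gamma y)\leq R}\delta_{\gamma y}\otimes\delta_{\gamma^{-1}x}
\]
on $\Xb\times\Xb$.

\begin{mainthm}
Suppose that $\dim M\leq 3$ or, more generally, that $g$ is thin. Then $\mu_R^{x,y}$ converges weakly as $R\to\infty$ for all $x,y\in X$ if and only if the length spectrum is non-arithmetic. In that case
\[
\#\{\gamma\in\Gamma: d(x,\gamma y)\leq R\}\sim c(x,y)e^{hR}
\]
for a positive continuous function $c(x,y)$.
\end{mainthm}

Together with a construction, this gives the following answer to the question above.

\begin{volthm}\leavevmode
\begin{enumerate}
\item[(1)] If $\dim M\leq3$, or more generally if $g$ is thin, and if the length spectrum is non-arithmetic, then \eqref{eq:margulis} holds for a positive continuous function $c$.
\item[(2)] If $\dim M\geq3$, then $M$ carries a smooth metric with arithmetic length spectrum for which $e^{-hR}\Vol B(x,R)$ has no limit for some $x\in X$.
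\end{enumerate}
\end{volthm}

We do not decide whether thinness can be dropped from part (1) when $\dim M\geq4$. However, Proposition \ref{prop:screw} shows that non-arithmeticity does not imply the orbit asymptotics for cocompact actions on general geodesic spaces. So the Main Theorem has no proof by coarse geometry alone.

The Riemannian input comes from weak KAM theory. We control the ambiguity in distances by means of calibrated sub-actions, in the terminology of ergodic optimization (see \cite{CLT}). We then apply the Sard argument that Fathi, Figalli and Rifford \cite{FFR} used to study Mather quotients in low dimensions.

\subsection{An outline of the paper}

Section \ref{sec:prelim} recalls facts about the boundary and proves two elementary lemmas.

In Section \ref{sec:kernels} we record distances between translates of a large ball as kernels, which multiply in the min-plus sense. The ambiguity in distances is then described by a compact group $G$. The case of trivial $G$ resembles the memory loss property of max-plus matrix products studied by Mairesse \cite{Mai}.

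In Section \ref{sec:subactions} we use sub-actions to show that $G$ is totally disconnected. It follows that two kernels can differ by nearly any prescribed constant.

Section \ref{sec:proof} deduces the Main Theorem by studying invariant measures on the space of horofunctions. Section \ref{sec:volume} proves the Volume Growth Theorem and gives the non-smooth example.

\section{Preliminaries}\label{sec:prelim}

\subsection{The boundary}

Fix $o\in X$ and a metric inducing the topology of $\Xb$. Write $(\cdot|\cdot)_o$ for the Gromov product. We use the following standard facts; see \cite{BH,KB}.

\begin{itemize}
\item[(F1)] The boundary has no isolated points, and $\Gamma$ acts minimally on it. Only finitely many elements fix three given distinct boundary points. The pairs $(\gamma^-,\gamma^+)$ of repelling and attracting fixed points of infinite order elements are dense in $\partial X\times\partial X$.
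\item[(F2)] If $\gamma_n^{\pm1}o\to\zeta^\pm\in\partial X$, then $\gamma_n\to\zeta^+$ uniformly on compact subsets of $\Xb\setminus\{\zeta^-\}$.
\item[(F3)] Points with large Gromov product are close in $\Xb$. In particular, this holds for two points far from $o$ at a bounded distance from each other. On a pair of disjoint compact subsets of $\Xb$ the Gromov product is bounded, so all geodesics from one to the other meet a fixed ball.
\end{itemize}

Until the end of Section \ref{sec:proof} we assume that $g$ is thin. Fix $\xi^\pm$ as in Definition \ref{def:thin}, and disjoint compact neighborhoods $U^\pm$ of $\xi^\pm$ in $\Xb$. By (F3) there is a closed ball $B$, with center $o$ and radius $r$, such that
\begin{equation}\label{eq:cut}
d(z^-,z^+)=\min_{p\in B}\big(d(z^-,p)+d(p,z^+)\big)\qquad\text{for }z^\pm\in U^\pm\cap X.
\end{equation}

\subsection{A covering lemma}

Give $\partial X$ a visual metric comparable to $e^{-\kappa(\cdot|\cdot)_o}$, and let $D(\xi,\rho)$ denote its balls.

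\begin{theorem}[Coornaert \cite{Coo}]\label{thm:coo}
We have $h>0$ and $\#\{\gamma:d(o,\gamma o)\leq R\}\asymp e^{hR}$ for $R\geq0$. There is a probability measure $\nu$ on $\partial X$ with the following properties.
\begin{itemize}
\item[(i)] $\nu(\gamma Y)\geq C^{-1}e^{-hd(o,\gamma o)}\nu(Y)$ for all $\gamma\in\Gamma$ and Borel $Y\subset\partial X$.
\item[(ii)] $\nu(D(\xi,e^{-\kappa s}))\asymp e^{-hs}$ for $\xi\in\partial X$ and $s\geq0$.
\item[(iii)] For a fixed large $r'$, the shadow of $z\in X$, that is, the set of endpoints of rays from $o$ that meet $B(z,r')$, has measure $\asymp e^{-hd(o,z)}$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:cover}
Let $Y\subset U^+\cap\partial X$ be closed, with nonempty interior in $\partial X$. Let $L\subset X$ be compact and let $\eta>0$. There are countably many $\gamma_i\in\Gamma$ with $\gamma_i^{-1}L\subset U^-$ such that the sets $\gamma_iY$ are pairwise disjoint, have diameter less than $\eta$, and cover $\nu$-almost all of $\partial X$.
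\end{lemma}

\begin{proof}
Assume $o\in L$. By minimality, $\partial X$ is covered by the sets $\tau\Int U^-$ with $\tau$ in some finite set $F\subset\Gamma$. Let $\xi\in\partial X$, let $z$ be the point at distance $s$ on a ray from $o$ to $\xi$, and choose $\gamma'$ with $d(\gamma'o,z)\leq\diam M$. For large $s$, uniformly in $\xi$, (F3) shows that $\gamma'^{-1}L\subset\tau U^-$ for some $\tau\in F$.

Put $\gamma=\gamma'\tau$. Then $\gamma^{-1}L\subset U^-$, and $d(\gamma o,z)$ is bounded. For $\zeta\in Y$ the product $(o|\gamma\zeta)_{\gamma o}=(\gamma^{-1}o|\zeta)_o$ is bounded, so $(\xi|\gamma\zeta)_o\geq s-C$. Thus $\gamma Y\subset D(\xi,C'e^{-\kappa s})$. By Theorem \ref{thm:coo}(i) and (ii), every sufficiently small ball therefore contains a translate of the required kind which occupies a fixed proportion of its measure.

By (ii) and the $5r$-covering lemma, every open set contains finitely many disjoint such translates which occupy a fixed proportion of its measure. Start with $\partial X$, remove these closed sets, and repeat.
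\end{proof}

\subsection{A Sard lemma}

The next lemma is a borderline case of Sard's theorem (cf.\ \cite{Bat}). We include a proof.

\begin{lemma}\label{lem:sard}
Let $E\subset\R^2$ be compact, and let $w:E\to\R$ satisfy $|w(z)-w(z')|\leq C|z-z'|^2$. Then $w(E)$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Fix $m\geq1$. Consider the squares of a grid of mesh $\rho\leq1$ which meet $E$, and divide each into $m^2$ equal subsquares. Call a square \emph{full} if all its subsquares meet $E$.

Two points of $E$ in a full square are joined by a chain in $E$ with at most $2m$ steps, each of length at most $\sqrt5\rho/m$. So $w$ oscillates by at most $10C\rho^2/m$ there. The full squares thus contribute $O(1/m)$ to the measure of $w(E)$, uniformly in $\rho$.

On any other square $w$ oscillates by at most $2C\rho^2$. The total area of these squares is at most $m^2$ times the area of $\{z:0<\operatorname{dist}(z,E)\leq2\rho\}$, which tends to $0$ with $\rho$. Let $\rho\to0$ and then $m\to\infty$.
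\end{proof}

\section{Distance kernels and their limits}\label{sec:kernels}

The ball $B$ serves as a cross-section for the geodesics running from $U^-$ to $U^+$. In this section we describe distances between its translates algebraically.

\subsection{A semigroup of kernels}

Let $\cK$ be the space of functions $B\times B\to\R$ that are $1$-Lipschitz in each variable, with the distance given by the sup norm. It carries the associative product
\[
(k\otimes k')(p,q)=\min_{z\in B}\big(k(p,z)+k'(z,q)\big).
\]
This product is $1$-Lipschitz in each factor and commutes with adding constants. By Arzel\`a--Ascoli, the quotient $\cK/\R$ by constants is a compact topological semigroup. We write $[k]$ for the class of $k$.

Define
\[
\Sigma=\{\gamma\in\Gamma:\gamma(B\cup U^+)\subset U^+,\ \gamma^{-1}(B\cup U^-)\subset U^-\},
\qquad k_\gamma(p,q)=d(p,\gamma q).
\]
Then $\Sigma$ is a semigroup. Applying \eqref{eq:cut} to $\sigma^{-1}p$ and $\tau q$ gives
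\[
k_{\sigma\tau}=k_\sigma\otimes k_\tau\qquad\text{for }\sigma,\tau\in\Sigma.
\]
By (F2), for boundary points $\zeta^\pm$,
\begin{equation}\label{eq:enter}
\gamma_n^{\pm1}o\to\zeta^\pm\in\Int U^\pm\quad\Longrightarrow\quad\gamma_n\in\Sigma\text{ for all large }n.
\end{equation}

Call a sequence $(\sigma_n)$ in $\Sigma$ \emph{axial} if $\sigma_n^{\pm1}o\to\xi^\pm$. Axial sequences exist by (F1) and \eqref{eq:enter}. Let $S\subset\cK/\R$ be the set of limits of $[k_{\sigma_n}]$ along axial sequences. It is nonempty, and it is closed by a diagonal argument. If $(\sigma_n)$ and $(\sigma_n')$ are axial and $\tau\in\Sigma\cup\{1\}$, then $(\sigma_n\tau\sigma_n')$ is axial by (F2). Hence $S$ is a compact semigroup, and
\begin{equation}\label{eq:absorb}
S\otimes[k_\tau]\otimes S\subset S\qquad\text{for }\tau\in\Sigma.
\end{equation}

\subsection{The group of an idempotent}

We need one fact from the structure theory of compact semigroups.

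\begin{theorem}[\cite{Num}]
A nonempty compact Hausdorff semigroup $S$ with jointly continuous multiplication contains an idempotent $\iota$ such that $\iota S\iota$ is a compact topological group.
\end{theorem}

Fix such an idempotent $[e]\in S$, and normalize its representative so that $e\otimes e=e$. Fix an axial sequence and constants with
\begin{equation}\label{eq:e}
e=\lim_{n\to\infty}(k_{\sigma_n}-b_n).
\end{equation}
The set $\Gt=\{k\in\cK:[k]\in[e]\otimes S\otimes[e]\}$ is a group with identity $e$. Using Haar probability measure on $\Gt/\R$, define
\[
\chi(k)=\int_{\Gt/\R}\big((k\otimes k')(o,o)-k'(o,o)\big)\,d[k'],\qquad k\in\Gt.
\]
The integrand depends only on $[k']$, and invariance of Haar measure shows that $\chi:\Gt\to\R$ is a homomorphism. Directly from the definition,
\begin{equation}\label{eq:chi}
\chi(k+b)=\chi(k)+b,\qquad|\chi(k)-\chi(k')|\leq\|k-k'\|,\qquad|\chi(k)-k(o,o)|\leq2r.
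\end{equation}
In particular $\chi(k)=\lim_nk^{\otimes n}(o,o)/n$, and $G=\ker\chi$ is a compact group isomorphic to $\Gt/\R$.

\subsection{Arithmeticity}

By \eqref{eq:absorb}, $e\otimes k_\tau\otimes e\in\Gt$ for $\tau\in\Sigma$. Put
\[
\lh(\tau)=\chi(e\otimes k_\tau\otimes e).
\]

\begin{lemma}\label{lem:arith}
If the length spectrum is non-arithmetic, then $\lh(\Sigma)$ generates a dense subgroup of $\R$.
\end{lemma}

\begin{proof}
Otherwise $\lh(\Sigma)\subset c\Z$ for some $c>0$. Let $\gamma\in\Gamma$ have infinite order. Choose $\alpha,\beta\in\Gamma$ with $\alpha\gamma^+\in\Int U^+$ and $\beta^{-1}\gamma^-\in\Int U^-$. By \eqref{eq:enter}, $\tau_n=\alpha\gamma^n\beta$ lies in $\Sigma$ for large $n$. By \eqref{eq:chi}, $\lh(\tau_n)/n\to\ell(\gamma)$.

Let $B'$ be a closed ball of radius $r_0$ centered on a line from $\gamma^-$ to $\gamma^+$. The $\gamma$-orbit of its center stays within a distance of this line that depends only on the hyperbolicity constant. By thinness of geodesic quadrilaterals, we can choose $r_0$ depending only on $X$, and then $i$ depending on $\gamma,\alpha,\beta$, with the following property. For $n,j\geq i$ and $p,q\in B$, a minimizing geodesic from $\alpha^{-1}p$ to $\gamma^{i+n+j}\beta q$ meets $\gamma^iB'$ and afterwards $\gamma^{i+n}B'$. Writing $K_n(z,z')=d(z,\gamma^nz')$, we get
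\begin{equation}\label{eq:middle}
k_{\tau_{i+n+j}}(p,q)=\min_{z,z'\in B'}\big(d(\alpha^{-1}p,\gamma^iz)+K_n(z,z')+d(z',\gamma^j\beta q)\big).
\end{equation}

Balls of radius $r_0$ are uniformly totally bounded, and the $K_n$ are $1$-Lipschitz in each variable. So there is an integer $Q$, depending only on $X$ and $c$, such that $\sup_{B'\times B'}|K_m-K_n-b|<c/2$ for some $i\leq n<m\leq i+Q$ and some $b\in\R$. By \eqref{eq:middle} and \eqref{eq:chi},
\[
|\lh(\tau_{i+m+j})-\lh(\tau_{i+n+j})-b|<c/2\qquad\text{for all large }j.
\]
Hence $\lh(\tau_{i+m+j})-\lh(\tau_{i+n+j})$ is the same element of $c\Z$ for all large $j$. Summing over $j$ in a progression of step $m-n$ identifies this element as $(m-n)\ell(\gamma)$. Therefore $\ell(\Gamma)\subset(c/Q!)\Z$.
\end{proof}

\section{Sub-actions for the idempotent kernel}\label{sec:subactions}

This section is devoted to the following proposition.

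\begin{proposition}\label{prop:shift}
Suppose the length spectrum is non-arithmetic. For all $t\in\R$ and $\epsilon>0$ there are $\alpha,\beta\in\Sigma$ with
\[
\|k_\alpha-k_\beta-t\|<\epsilon.
\]
\end{proposition}

The kernel $e$ plays the role of a Peierls barrier, and we borrow the corresponding vocabulary.

\begin{definition}
The \emph{Aubry set} of $e$ is $A=\{a\in B:e(a,a)=0\}$. For $k\in\cK$ and $\omega\in C(B)$, put $(k\otimes\omega)(p)=\min_q(k(p,q)+\omega(q))$. We call $\omega$ a \emph{calibrated sub-action} if $e\otimes\omega=\omega$.
\end{definition}

\begin{proposition}\label{prop:disconnected}
The set $A$ is nonempty. For $a\in A$ and $q\in B$, the compact set $\{k(a,q):k\in G\}$ has Lebesgue measure zero. The group $G$ is totally disconnected.
\end{proposition}

We first deduce Proposition \ref{prop:shift} from this.

\begin{proof}[Proof of Proposition \ref{prop:shift}]
In a compact totally disconnected group, every neighborhood of the identity contains a normal subgroup of finite index. So there is $N\geq1$ such that
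\[
\|k^{\otimes N}-N\chi(k)-e\|<\epsilon/4\qquad\text{for all }k\in\Gt.
\]
By Lemma \ref{lem:arith}, there are products $k_1$ and $k_2$ of kernels of the form $e\otimes k_\tau\otimes e$ with $|N(\chi(k_1)-\chi(k_2))-t|<\epsilon/4$. Then $\|k_1^{\otimes N}-k_2^{\otimes N}-t\|<3\epsilon/4$.

Since $e$ is idempotent, we can write $k_1^{\otimes N}$ and $k_2^{\otimes N}$ as words in $e$ and the $k_\tau$ with the same number of letters $e$. Replace each $e$ by $k_{\sigma_n}-b_n$, with $n$ large. The constants $b_n$ cancel in the difference, and the resulting words in $\sigma_n$ and the $\tau$'s are the required $\alpha$ and $\beta$.
\end{proof}

The proof of Proposition \ref{prop:disconnected} rests on two lemmas. The first is the usual representation of a barrier by its Aubry set.

\begin{lemma}\label{lem:aubry}
For all $p,q\in B$ there is $a\in A$ with $e(p,q)=e(p,a)+e(a,q)$.
\end{lemma}

\begin{proof}
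Since $e=e^{\otimes n}$, there is a chain $p=p_0,\dots,p_n=q$ with $e(p,q)=\sum e(p_i,p_{i+1})$. The kernel $e$ satisfies the triangle inequality, so for $0<i<j<n$,
\[
e(p,q)=e(p,p_i)+e(p_i,q)=e(p,p_i)+e(p_i,p_j)+e(p_j,q).
\]
As $n\to\infty$ we can choose $i<j$ so that, along a subsequence, $p_i$ and $p_j$ converge to the same point $a$. The two identities give the claim.
\end{proof}

The second lemma is the only place where we use the smoothness and thinness of $g$. Its proof adapts the argument of \cite{FFR}.

\begin{lemma}\label{lem:null}
If $\omega_1$ and $\omega_2$ are calibrated sub-actions, then $(\omega_1-\omega_2)(A)$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Pass to a subsequence in \eqref{eq:e} so that the limits
\[
u^+(z,q)=\lim_n\big(d(z,\sigma_nq)-b_n\big),\qquad u^-(p,z)=\lim_n\big(d(\sigma_n^{-1}p,z)-b_n\big)
\]
exist locally uniformly, for $z\in X$ and $p,q\in B$. Both extend $e$. Since $d(\sigma_n^{-1}p,\sigma_nq)=(k_{\sigma_n}\otimes k_{\sigma_n})(p,q)$, the triangle inequality gives
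\begin{equation}\label{eq:sandwich}
u^-(p,z)+u^+(z,q)\geq e(p,q).
\end{equation}
Extend $\omega_i$ to a $1$-Lipschitz function on $X$ by $\omega_i(z)=\min_{q\in B}(u^+(z,q)+\omega_i(q))$, and put $w=\omega_1-\omega_2$.

Fix $a\in A$ and let $v=u^-(a,\cdot)$, so that $v(a)=0$. By \eqref{eq:sandwich},
\begin{equation}\label{eq:min}
v+\omega_i\geq\omega_i(a)\quad\text{on }X,\qquad i=1,2.
\end{equation}
Minimizing segments from $a$ to $\sigma_n^{\pm1}a$ subconverge to rays $c^\pm$ from $a$ to $\xi^\pm$, with $v(c^-(s))=-s$ and $u^+(c^+(s),a)=-s$. By \eqref{eq:sandwich}, $v(c^+(s))\geq s$. As $v$ is $1$-Lipschitz, the two rays form a line from $\xi^-$ to $\xi^+$. Also, \eqref{eq:min} and the Lipschitz bound give $\omega_i(c^-(s))=\omega_i(a)+s$. So along $c^-$, equality holds in \eqref{eq:min} and $w$ has the constant value $w(a)$.

The curvature of $X$ is bounded. By the second variation formula there is thus a constant $C$ with the following property. If $F$ is the distance from a point at least $1$ away from $z$, then for some unit covector $P$ at $z$,
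\begin{equation}\label{eq:semiconcave}
F(\exp_zV)\leq F(z)+P(V)+C|V|^2\qquad\text{for all }V\in T_zX.
\end{equation}
This property survives adding constants, taking limits and taking minima. So it holds for $v,\omega_1,\omega_2$ at every point.

Let $z$ lie on $c^-$, and let $P$ be a covector for $v$ at $z$. Since $z$ minimizes $v+\omega_i$,
\[
\omega_i(\exp_zV)\geq\omega_i(z)-P(V)-C|V|^2.
\]
The covector for $\omega_i$ in \eqref{eq:semiconcave} must then be $-P$, for both values of $i$. Subtracting, we see that $c^-$ lies in the closed set
\[
E=\{z\in X:|w(z')-w(z)|\leq2C\,d(z,z')^2\text{ for all }z'\in X\},
\]
which does not depend on $a$.

By thinness, the lines from $\xi^-$ to $\xi^+$ are covered by countably many compact coordinate balls of submanifolds of dimension at most $3$. By Baire's theorem, one of these contains a nontrivial subarc of $c^-$. Some coordinate takes a rational value on this subarc. Hence $w(A)$ is contained in the countable union of the sets $w(E\cap H)$, where $H$ ranges over the rational coordinate slices of these balls. Each slice has dimension at most $2$, so each $w(E\cap H)$ is null by Lemma \ref{lem:sard}.
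\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:disconnected}]
The set $A$ is nonempty by Lemma \ref{lem:aubry}. Define $\omega(p)=\min_{k\in G}k(p,o)$. Then $k\otimes\omega=\omega$ for every $k\in G$. In particular, $\omega$ is a calibrated sub-action.

Let $a\in A$ and $k\in G$. Since $(k\otimes k^{-1})(a,a)=0$, there is $a'\in B$ with $k(a,a')+k^{-1}(a',a)=0$. For every $q\in B$,
\[
k(a,q)\leq k(a,a')+e(a',q)\leq k(a,a')+k^{-1}(a',a)+k(a,q)=k(a,q).
\]
Thus $k(a,q)=k(a,a')+e(a',q)$. Taking $q=a'$ shows that $a'\in A$. Adding $\omega(q)$ and minimizing over $q$ gives $\omega(a)=k(a,a')+\omega(a')$. Therefore
\[
k(a,q)=\omega(a)+\big(e(a',q)-\omega(a')\big).
\]
The function $e(\cdot,q)$ is a calibrated sub-action. By Lemma \ref{lem:null}, for fixed $a$ and $q$ these values lie in a null set.

Consequently each continuous function $k\mapsto k(a,q)$ is constant on connected subsets of $G$. These functions separate points: from $k=e\otimes k$ and Lemma \ref{lem:aubry} we get $k(p,q)=\min_{a\in A}(e(p,a)+k(a,q))$. So $G$ is totally disconnected.
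\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first show that, in the non-arithmetic case, the normalized counting functions vary slowly. We then upgrade slow variation to convergence, and finally prove the converse.

\subsection{Measures on horofunctions}

Let $\Omega$ be the closure of
\[
\{(d(\cdot,z)-R,\,z):z\in X,\ R\in\R\}
\]
in $C(X)\times\Xb$, where $C(X)$ has the topology of locally uniform convergence. The sets $\{(u,\xi)\in\Omega:|u(o)|\leq s\}$ are compact. The group $\Gamma$ acts on $\Omega$ and commutes with the maps $T_t(u,\xi)=(u+t,\xi)$. Let $\pi(u,\xi)=\xi$.

For $y\in X$ and a nonnegative $\psi\in C(\Xb)$, define
\[
\lambda_R^{y,\psi}=e^{-hR}\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}o)\,\delta_{(d(\cdot,\gamma y)-R,\,\gamma y)}.
\]
By Theorem \ref{thm:coo},
\begin{equation}\label{eq:growth}
\lambda_R^{y,\psi}\{u(o)<s\}\leq Ce^{hs}\qquad\text{for all }R,s\in\R.
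\end{equation}
So these measures are precompact in the vague topology.

Let $\lambda$ be a limit point as $R\to\infty$. It satisfies \eqref{eq:growth} and is carried by $\pi^{-1}(\partial X)$. It is $\Gamma$-invariant, because $\psi(\gamma^{-1}\tau o)-\psi(\gamma^{-1}o)\to0$ as $\gamma\to\infty$, for each fixed $\tau$.

For fixed $s$, the shadows of the points $\gamma y$ with $|d(o,\gamma y)-R|\leq s$ have bounded overlap and measure $\asymp e^{-hR}$. For large $R$, each is close to its point $\gamma y$ in $\Xb$. It follows that
\begin{equation}\label{eq:ac}
\pi_*(\varphi\lambda)\leq C_\varphi\,\nu\qquad\text{for every nonnegative }\varphi\in C_c(\Omega).
\end{equation}

The next proof is in the spirit of the essential value arguments used to classify horocycle invariant measures, as in \cite{LS}.

\begin{proposition}\label{prop:conformal}
Suppose the length spectrum is non-arithmetic. Then every limit point $\lambda$ satisfies
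\[
\lambda(\varphi\circ T_t)=e^{-ht}\lambda(\varphi)\qquad\text{for all }t\in\R,\ \varphi\in C_c(\Omega).
\]
Consequently $\lambda^{y,\psi}_{R+t}(\varphi)-\lambda^{y,\psi}_R(\varphi)\to0$ as $R\to\infty$, for each fixed $t$ and $\varphi$.
\end{proposition}

\begin{proof}
The last assertion follows from the first, because $\lambda^{y,\psi}_{R+t}(\varphi)=e^{-ht}\lambda^{y,\psi}_R(\varphi\circ T_{-t})$. It suffices to prove the first for all large $t$.

By (F1), only finitely many $\tau\in\Gamma$ fix $\partial X\cap\Int U^+$ pointwise. Take $t$ larger than $d(o,\tau o)+1$ for all of them. Let $0<\epsilon<1$, and take $\alpha,\beta$ from Proposition \ref{prop:shift}. Then $d(\alpha o,\beta o)>t-1$, so $\beta^{-1}\alpha$ moves a point of $\partial X\cap\Int U^+$. Hence there is a closed set $Z\subset\partial X\cap\Int U^+$, with nonempty interior in $\partial X$, such that $\alpha Z\cap\beta Z=\emptyset$.

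Apply Lemma \ref{lem:cover} with $Y=\alpha Z\cup\beta Z$, with $L$ the closed ball of radius $1/\epsilon$ about $o$, and with $\eta=\epsilon$. Let $\Theta$ act as $\gamma_i\alpha\beta^{-1}\gamma_i^{-1}$ on $\pi^{-1}(\gamma_i\beta Z)$, and as the inverse of this element on $\pi^{-1}(\gamma_i\alpha Z)$. By \eqref{eq:ac}, $\Theta$ is defined $\lambda$-almost everywhere. It is an involution preserving $\lambda$. Put $D_\epsilon=\bigcup_i\gamma_i\beta Z$.

Let $(w,\zeta)\in\Omega$ with $\zeta\in Z$. Then $w$ is a limit of functions $d(\cdot,z_n)-R_n$ with $z_n\in U^+$. For $\tau\in\{\alpha,\beta\}$ and $z\in L$, two applications of \eqref{eq:cut} give
\[
(\gamma_i\tau w)(z)=\min_{p,q\in B}\big(d(\gamma_i^{-1}z,p)+k_\tau(p,q)+w(q)\big).
\]
So, on $L$ and up to an error $\epsilon$, the map $\Theta$ adds $t$ to the functions over $D_\epsilon$ and subtracts $t$ from the others. It moves boundary points by less than $\epsilon$.

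Let $\epsilon\to0$ along a sequence for which $1_{D_\epsilon}$ has a weak-$*$ limit $\vartheta$ in $L^\infty(\nu)$. Then $0\leq\vartheta\leq1$. The identity $\lambda(\varphi)=\lambda(\varphi\circ\Theta)$, uniform continuity of $\varphi$, and \eqref{eq:ac} give
\begin{equation}\label{eq:average}
\lambda(\varphi)=\int\big((\vartheta\circ\pi)\,\varphi\circ T_t+(1-\vartheta\circ\pi)\,\varphi\circ T_{-t}\big)\,d\lambda
\qquad\text{for }\varphi\in C_c(\Omega).
\end{equation}

Fix $\varphi\geq0$. For $n\in\Z$, let $a_n$ be the density of $\pi_*((\varphi\circ T_{nt})\lambda)$ with respect to $\nu$. Apply \eqref{eq:average} to products of $\varphi\circ T_{nt}$ with continuous functions of $\pi$, and use \eqref{eq:growth}. We obtain
\[
a_n=\vartheta a_{n+1}+(1-\vartheta)a_{n-1}\quad\text{a.e.},\qquad\int a_n\,d\nu\leq C'e^{-hnt}\quad\text{for all }n\in\Z.
\]
In particular $a_n\to0$ almost everywhere as $n\to+\infty$.

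Where $\vartheta\in\{0,1\}$, the sequence $(a_n)$ is constant, hence zero. Elsewhere put $\rho=(1-\vartheta)/\vartheta$. Then $a_{n+1}-\rho a_n$ is independent of $n$, hence zero, and $a_n=\rho^na_0$. So the integrals $\int_{\{a_0>0\}}(\rho e^{ht})^na_0\,d\nu$ are bounded over all $n\in\Z$. This forces $\rho=e^{-ht}$ almost everywhere on $\{a_0>0\}$. Thus $a_1=e^{-ht}a_0$, as required.
\end{proof}

\subsection{From slow variation to convergence}

Fix $x,y\in X$, nonnegative $\psi_1,\psi_2\in C(\Xb)$, and $f\in C_c(\R)$. Put
\[
\mathcal N(R)=e^{-hR}\sum_{\gamma\in\Gamma}\psi_1(\gamma y)\,\psi_2(\gamma^{-1}x)\,f(d(x,\gamma y)-R).
\]
The next lemma comes from cutting each segment from $x$ to $\gamma y$ in two.

\begin{lemma}\label{lem:pairing}
There is $\Phi\in C_c(\Omega\times\Omega)$ such that
\[
\mathcal N(R+R')-(\lambda_R^{x,\psi_1}\times\lambda_{R'}^{y,\psi_2})(\Phi)\to0\qquad\text{as }\min(R,R')\to\infty.
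\]
\end{lemma}

\begin{proof}
Let $f$ be supported in $[-s_0,s_0]$. Choose a nonnegative $\theta\in C_c(\R)$ with $\theta(s)=1$ for $|s|\leq s_0+\diam M$. For functions $u,v$ on $X$, put $W(z)=\theta(u(z))\theta(v(z))$. For a closed ball $B_1$ about $o$, of large radius $r_1$, define
\[
\Phi(u,v)=f\Big(\min_{B_1}(u+v)\Big)\,\frac{W(o)}{\max\big(1,\sum_{\tau\in\Gamma,\,\tau o\in B_1}W(\tau o)\big)}.
\]
This defines a continuous function with compact support on $\Omega\times\Omega$.

Let $u=d(\cdot,p)-R$ and $v=d(\cdot,q)-R'$, with $R,R'\geq s_0$. We claim that, if $r_1$ is large,
\begin{equation}\label{eq:Phi}
\Phi(u,v)=f\big(d(p,q)-R-R'\big)\,\frac{W(o)}{\sum_{\tau\in\Gamma}W(\tau o)},
\end{equation}
where the right side is read as $0$ when the first factor vanishes.

Note that $d(p,q)-R-R'=\min_X(u+v)$. Suppose this number lies in $[-s_0,s_0]$, and let $m$ be the point at distance $R$ from $p$ on a minimizing segment to $q$. Then $W=1$ at an orbit point nearest to $m$, so the denominator in \eqref{eq:Phi} is at least $1$. By hyperbolicity, $W$ vanishes outside a ball of uniform radius about $m$. If $W(o)\neq0$, this ball lies in $B_1$, and \eqref{eq:Phi} follows. If $W(o)=0$, both sides vanish.

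It remains to check that $\Phi(u,v)\neq0$ implies $\min_{B_1}(u+v)=\min_X(u+v)$. Moving from $o$ toward $p$ by the distance $s=\min(r_1,(p|q)_o)$ lowers $u+v$ by at least $2s-C$. So $\Phi(u,v)\neq0$ bounds $s$ independently of $r_1$. For large $r_1$ this bounds $(p|q)_o$, and the segment from $p$ to $q$ meets $B_1$. This proves the claim.

Now take $p=\gamma_1x$ and $q=\gamma_2y$. Summing \eqref{eq:Phi} over the pairs with $\gamma_1^{-1}\gamma_2=\gamma$ gives exactly $f(d(x,\gamma y)-R-R')$. For a contributing pair, the segment from $x$ to $\gamma y$ passes boundedly close to $\gamma_1^{-1}o$. By (F3), $\psi_1(\gamma y)-\psi_1(\gamma_1^{-1}o)\to0$ uniformly, and likewise $\psi_2(\gamma^{-1}x)-\psi_2(\gamma_2^{-1}o)\to0$. There are $O(e^{h(R+R')})$ contributing pairs, so the lemma follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem in the non-arithmetic case]
Let $\varphi(u,\xi)=\psi_1(\xi)f(u(x))$. Then $\mathcal N(R)=\lambda_R^{y,\psi_2}(\varphi)+o(1)$. By Proposition \ref{prop:conformal},
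\begin{equation}\label{eq:slow}
\mathcal N(R+t)-\mathcal N(R)\to0\qquad\text{for each fixed }t.
\end{equation}

Choose $R_j\to\infty$ such that $\lambda_{R_j}^{x,\psi_1}$ has a limit $\lambda$, and put $m(R')=(\lambda\times\lambda_{R'}^{y,\psi_2})(\Phi)$. The functions $\int\Phi(\cdot,v)\,d\lambda_{R'}^{y,\psi_2}(v)$ are uniformly bounded, equicontinuous, and supported in one compact set. So Lemma \ref{lem:pairing} shows that for each $\epsilon>0$ there are $j_0$ and $R_*$ with
\[
|\mathcal N(R_j+R')-m(R')|<\epsilon\qquad\text{for all }j\geq j_0,\ R'\geq R_*.
\]
Let $j\to\infty$ and use \eqref{eq:slow}. This gives $|m(R')-m(R'')|\leq2\epsilon$ for all $R',R''\geq R_*$. Taking $j=j_0$, we see that $\mathcal N$ oscillates by at most $4\epsilon$ on $[R_{j_0}+R_*,\infty)$. Hence $\mathcal N(R)$ converges.

As a functional of $f$, the limit is a Radon measure on $\R$. By Proposition \ref{prop:conformal} it is a multiple of $e^{hs}ds$, so it has no atoms. The terms with $d(x,\gamma y)\leq R-s$ contribute $O(e^{-hs})$. We may therefore replace $f$ by the indicator of $(-\infty,0]$, and $\int\psi_1(z)\psi_2(z')\,d\mu_R^{x,y}$ converges. Such products span a dense subspace of $C(\Xb\times\Xb)$, and the masses are bounded. So $\mu_R^{x,y}$ converges weakly.

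The limiting mass $c(x,y)$ is positive by Theorem \ref{thm:coo}. By the triangle inequality, $\log c$ is $h$-Lipschitz in each variable.
\end{proof}

\subsection{The arithmetic case}

\begin{proof}[End of the proof of the Main Theorem]
Suppose $\ell(\Gamma)\subset c\Z$, and let $a\in A$. We show that $\mu_R^{a,a}$ does not converge.

By Proposition \ref{prop:disconnected}, $E=\{k(a,a):k\in G\}$ is compact and null. So for small $\epsilon$, the $c$-periodic set $E'=c\Z+E+[-4\epsilon,4\epsilon]$ misses an interval. By \eqref{eq:e}, choose $\sigma\in\Sigma$ and $b\in\R$ with $\|k_\sigma-b-e\|<\epsilon$.

Let $\gamma=\sigma\tau\sigma$ with $\tau\in\Sigma$. Then $k_\gamma$ is within $2\epsilon$ of $k=e\otimes k_\tau\otimes e+2b\in\Gt$. Taking powers gives $|\ell(\gamma)-\chi(k)|\leq2\epsilon$. Since $k(a,a)\in\chi(k)+E$, we conclude that $d(a,\gamma a)\in E'$.

Choose nonnegative $\psi_1,\psi_2\in C(\Xb)$, supported in $\sigma\Int U^+$ and $\sigma^{-1}\Int U^-$ respectively, each equal to $1$ near some boundary point. By \eqref{eq:enter} and (F3), all but finitely many $\gamma$ with $\psi_1(\gamma a)\psi_2(\gamma^{-1}a)\neq0$ lie in $\sigma\Sigma\sigma$. Hence
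\[
F(R)=\sum_{d(a,\gamma a)\leq R}\psi_1(\gamma a)\,\psi_2(\gamma^{-1}a)
\]
is constant on arbitrarily distant intervals of a fixed positive length. So $e^{-hR}F(R)$ has no positive limit.

It does not tend to $0$ either. By minimality and (F3), there is a finite subset of $\Gamma$ such that all but finitely many $\gamma$ can be multiplied on the left and right by its elements so as to have weight $1$ in this sum. Theorem \ref{thm:coo} then gives $\liminf e^{-hR}F(R)>0$.
\end{proof}

\section{Volume growth}\label{sec:volume}

Part (1) of the Volume Growth Theorem follows from the Main Theorem by dominated convergence. Indeed, for a bounded fundamental domain $\mathcal F$,
\[
\Vol B(x,R)=\int_{\mathcal F}\#\{\gamma:d(x,\gamma y)\leq R\}\,d\Vol(y).
\]
The rest of the section gives the two examples.

\subsection{Smooth metrics that imitate a Cayley graph}

Let $n=\dim M\geq3$. Embed in $M$ a rose $Y$ whose petals represent generators of $\Gamma$. Give each petal length $1$, and let $x$ be the midpoint of the first petal. For $\gamma\in\Gamma=\pi_1(M,x)$, let $|\gamma|$ be the least length of a loop in $Y$ at $x$ representing $\gamma$. This is an integer, and it differs from a word length by a bounded amount. We also write $x$ for the corresponding point of $X$.

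The next lemma combines Hedlund's idea of short tunnels \cite{Hed} with a horseshoe. The horseshoe lets the tunnels branch at no cost in length.

\begin{lemma}\label{lem:tunnels}
For every $\epsilon>0$ there are a smooth metric $g$ on $M$ and a compact set $K\subset M$, with $x$ on its topological boundary, such that
\begin{equation}\label{eq:word}
|\gamma|\leq d(x,\gamma x)\leq|\gamma|+2\epsilon\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
The upper bound is realized by loops in $K$.
\end{lemma}

\begin{proof}
The midpoints of the petals cut $Y$ into a star whose legs have length $1/2$. For a leg $a$, let $-a$ be the other leg of the same petal. Put
\[
\widehat Q=[-1,2]^2\times[-1,1]^{n-3},\qquad Q=[0,1]^2\times\{0\}\subset\widehat Q.
\]
Take disjoint boxes $\widehat Q\times[-\frac14,\frac14]$ in $M$, one for each petal, with the middle half of the petal running along $\{0\}\times[-\frac14,\frac14]$. We call $Q\times\{0\}$ the \emph{central square} of the box.

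Each leg $a$ crosses one end face of a box, and this face contains a copy $Q_a$ of $Q$. Name the two directions in $Q_a$ horizontal and vertical, with the names exchanged between $Q_a$ and $Q_{-a}$. In $Q_a$ choose disjoint closed vertical strips $Q_{ab}$ of full height, one for each leg $b\neq a$.

For each pair $\{a,b\}$ of distinct legs, attach a tube $D^{n-1}\times[0,\frac12]$ from a neighborhood of $Q_{ab}$ to a neighborhood of $Q_{ba}$. We require the following.
\begin{itemize}
\item The tubes are disjoint, meet the boxes only at their ends, and are homotopic to the corresponding paths in the star.
\item Their product structures smoothly continue those of the boxes.
\item Following the product lines maps $Q_{ab}$ affinely onto $Q_{ba}$, exchanging horizontal and vertical.
\end{itemize}
Disjoint tubes exist because $n\geq3$. The last condition can be arranged because equally oriented embeddings of a disc are isotopic, and the affine map may be composed with a reflection of the strip to correct its orientation.

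Let $N$ be the union of the boxes and tubes, and let $s$ denote the last coordinate in each of them. Choose a smooth metric $g_0$ on $M$ which has the form $ds^2+g_s$ on $N$, and for which the central squares have intrinsic diameter less than $\epsilon$. The coordinate $s$ defines a map $N\to Y$ that does not increase lengths and is homotopic in $M$ to the inclusion.

Let $K$ consist of the central squares and the product lines of length $1$ that join them through the strips. Then $K\subset\Int N$, and $x$ is a corner of a central square.

A full horizontal segment of $Q_a$ crosses every strip $Q_{ab}$. Its part in that strip is carried to a full vertical segment of $Q_b$, and then to a full horizontal segment of $Q_{-b}$. By induction, every non-backtracking loop of $Y$ at $x$ is the projection of a product line in $K$ of the same length. Joining the ends of this line to $x$ in the central square costs at most $2\epsilon$. This gives the upper bound for any metric equal to $g_0$ on $K$.

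Choose an open set $U$ with $K\subset U$ and $\overline U\subset\Int N$. Let $g=\rho^2g_0$, where $\rho\geq1$ is smooth, equals $1$ on $K$, and equals a large constant $\Lambda$ outside $U$. The preimage of $N$ in $X$ is connected and cocompact. So a path of $g_0$-length $l$ with endpoints in $N$ is homotopic, relative to its endpoints, to a path in $N$ of $g_0$-length at most $C(l+1)$. An excursion from $\overline U$ that leaves $N$ has $l$ bounded below, so $C(l+1)\leq\Lambda l$ if $\Lambda$ is large.

Replacing these excursions turns any loop at $x$ into a loop in $N$ whose $g_0$-length is at most the original $g$-length. Projecting to $Y$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of the Volume Growth Theorem, part (2)]
Take $g$ from Lemma \ref{lem:tunnels} with $\epsilon=1/20$. We will concentrate most of the volume near $x$.

Choose a small coordinate cube $J$ near $x$ and disjoint from $K$, with coordinates $z_1,\dots,z_n$. We can arrange that each point of $J$ is reached from $x$ by a path of length less than $\epsilon$ which, inside $J$, is parallel to the $z_1$-axis. Let $g'=g+\Lambda'\phi\,dz_2^2$, where $\phi\geq0$ is a nonzero smooth function supported in $\Int J$. These paths keep their lengths, while the $g'$-volume $V$ of $J$ tends to infinity with $\Lambda'$.

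Since $g'\geq g$, with equality on $K$, the estimate \eqref{eq:word} holds for $g'$. So $g$ and $g'$ have the same entropy $h$, and their stable lengths are those of a word metric. In a hyperbolic group these are rational with bounded denominators \cite[Theorem III.$\Gamma$.3.17]{BH}. The length spectrum of $g'$ is therefore arithmetic.

Let $j\geq0$ be an integer and let $j+\frac14\leq R\leq j+\frac34$. The $g'$-ball $B(x,R)$ contains the lifts of $J$ near the points $\gamma x$ with $|\gamma|\leq j$, and it misses all other lifts. The number $N_j$ of such $\gamma$ is at least $C^{-1}e^{hj}$. The rest of the ball has volume at most that of the $g$-ball of radius $R$, which is at most $Ce^{hj}$. Here $C$ does not depend on $\Lambda'$. Hence, for $g'$,
\[
\frac{\Vol B(x,j+\frac34)}{\Vol B(x,j+\frac14)}\leq\frac{VN_j+Ce^{hj}}{VN_j}\leq1+\frac{C^2}{V}.
\]
For large $\Lambda'$ the right side is less than $e^{h/2}$. If $e^{-hR}\Vol B(x,R)$ converged, its limit would be positive and these ratios would tend to $e^{h/2}$.
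\end{proof}

\subsection{The role of smoothness}

Finally, we show that the Main Theorem does not extend to arbitrary length metrics.

\begin{proposition}\label{prop:screw}
The free group of rank two acts properly and cocompactly by isometries on a proper geodesic $2$-complex, with non-arithmetic length spectrum, so that $e^{-hR}\#\{\gamma:d(x,\gamma y)\leq R\}$ has no limit for some $x,y$.
\end{proposition}

\begin{proof}
Start with the complete graph on the vertices $\pm1,\pm2$, with edges of length $1$. For $i=1,2$, add an edge from $i$ to $-i$ of length $l_i$, where $l_1=1$ and $l_2=\sqrt2$. Form the flat $\R/\Z$-bundle over this graph whose transport, in either direction, is $\theta\mapsto-\theta$ along an original edge and $\theta\mapsto l_i-\theta$ along an added edge. Give the cylinder over each edge the length element $|ds|+\frac12|d\theta|$.

Take the cover defined by the map to the free group that collapses the fibers and the complete graph. Its base is a tree of complete graphs. The generators have stable lengths $2$ and $1+\sqrt2$, so the length spectrum is non-arithmetic.

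Fix a vertex $v$ of the base, and let $D_\gamma$ be the distance from $v$ to $\gamma v$. The shortest path alternates between the two kinds of edges, so it transports $0$ to $\pm D_\gamma$ modulo $1$. Every other non-backtracking path is longer by at least $1$. Writing $\langle\cdot\rangle$ for the distance to $\Z$, we get
\[
d\big((v,0),\gamma(v,\theta)\big)=D_\gamma+\tfrac12\langle D_\gamma+\theta\rangle\qquad\text{for }\theta\in\{0,\tfrac12\}.
\]
The right side is strictly increasing in $D_\gamma$.

Suppose the limit exists for both values of $\theta$. Both limits $c_\theta$ are positive by \cite{Coo}, and
\[
\#\{\gamma:D_\gamma\leq s\}\sim c_\theta\exp\big(hs+\tfrac h2\langle s+\theta\rangle\big)
\]
for both. This is impossible, because $\langle s\rangle-\langle s+\frac12\rangle$ has no limit.
\end{proof}

\end{document}
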